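\documentclass[a4paper,10pt]{amsart}
\usepackage[top=0.9in,bottom=0.9in,left=1.2in,right=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title[Donaldson-Thomas theory in odd virtual dimension]{Donaldson-Thomas Theory For Calabi-Yau 4-Folds\\ In Odd Virtual Dimension}
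\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The integer valued $DT_4$ invariants of a Calabi-Yau 4-fold vanish when the real virtual dimension $r$ is odd. We refine the $DT_4$ virtual cycle by letting the phase of the holomorphic volume form vary. For odd $r$ the refinement is a deformation invariant mod $2$ homology class of degree $r+1$, whose Bockstein is the virtual cycle at a fixed phase. It needs no orientation. We construct it for stable bundles and for stable sheaves, and give reduced and semi-stable versions. On a single 4-fold with holonomy $SU(4)$ we show that it gives a non-zero invariant for every odd $r\geq-1$, while the Borisov-Joyce, Oh-Thomas and Bae-Kool-Park classes all vanish.
\end{abstract}
\maketitle

\textbf{Notations and conventions}. A Calabi-Yau 4-fold is a smooth complex projective 4-fold $X$ with a polarization $\OO_X(1)$ and a nowhere vanishing holomorphic four-form $\Omega$. We write $\Mb_c\supseteq\M_c\supseteq\M_c^{bdl}$ for the moduli spaces of Gieseker semi-stable sheaves, stable sheaves and slope-stable bundles with Chern character $c$. The virtual dimension is $r=2-\chi(\F,\F)$. The Serre duality form on $\Ext^2(\F,\F)$ is $q(o)=\int_X\tr(o\circ o)\wedge\Omega$.

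A \emph{family} $(X_s,c)$ is a smooth polarized family of Calabi-Yau 4-folds over a smooth algebraic curve $S$, with a relative volume form and a flat class $c$ which is of Hodge type on every fiber. Given a proper map $\mathcal N\to S$, homology classes on its fibers are \emph{deformation invariant} if, for each connected analytic open set $U\subseteq S$, the classes at all $s\in U$ have the same image in the homology of $\mathcal N|_U$.

We put $\Z_2=\Z/2\Z$. On the unit circle $S^1\subset\C$, we denote by $\lambda$ the M\"obius line bundle and by $\Z_-$ its orientation local system.

\section{Introduction}

Following Donaldson and Thomas \cite{DT}, Cao and Leung \cite{CL} studied the moduli space $\M_c^{DT_4}$ of solutions to
\begin{equation}\label{dt4}
F_+^{0,2}=0,\qquad i\Lambda F=\mathrm{const}\cdot\mathrm{id},
\end{equation}
inside the space $\mathcal B^*$ of irreducible unitary connections modulo gauge. Their main theorem assumes that $\Mb_c=\M_c^{bdl}\neq\emptyset$ and that an orientation is given. It produces a deformation invariant class $[\M_c^{DT_4}]^{vir}\in H_r(\mathcal B^*,\Z)$.

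Borisov and Joyce \cite{BJ} constructed a virtual class for every compact oriented moduli space of stable sheaves, and Oh and Thomas \cite{OT1,OT2} made it algebraic after inverting $2$. Its behaviour in families was settled by Park \cite{Pa}, and in the analytic category by Karpov \cite{Ka}. Orientations exist under a condition on $H^3(X,\Z)$ \cite{CGJ,JU}. When $c$ does not stay of Hodge type, Bae, Kool and Park \cite{BKP} defined a reduced class of degree $r+\rho_c$. Here $\rho_c$ is the rank of the form
\[
\mathsf B_c(\xi,\xi')=\int_X(\xi\lrcorner\,\xi'\lrcorner\, ch_2)\wedge\Omega,\qquad \xi,\xi'\in H^1(X,T_X).
\]

Parity limits all of these theories. For odd $r$ the Oh-Thomas class is zero by definition and the Borisov-Joyce class is $2$-torsion \cite{OT2}, so every integer valued invariant vanishes. The reduced class is zero for odd $r+\rho_c$. In this paper we show that there is a non-trivial theory in odd dimension, one degree higher.

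${}$\\
\textbf{Rotating the volume form}. The first equation in (\ref{dt4}) depends on $\Omega$. We solve it for all the forms $z\Omega$, $z\in S^1$, at once. The solutions do not change with $z$. However, one turn of the circle multiplies the self-dual obstruction space by $-1$, so the family is not virtually a product.

\begin{theorem}\label{A}(Theorem \ref{gauge})
Assume $\Mb_c=\M_c^{bdl}\ne\emptyset$. Let $\oo$ be the orientation local system on $\mathcal B^*$, which need not be trivial. There is a deformation invariant class
\[
[\M_c^{DT_4}]^{rot}\in H_{r+1}(\mathcal B^*\times S^1,\oo\boxtimes\Z_-^{\otimes r})
\]
whose intersection with $\mathcal B^*\times\{1\}$ is $[\M_c^{DT_4}]^{vir}$. For odd $r$ it is equivalent to a class
\[
[\M_c^{DT_4}]^{sec}\in H_{r+1}(\mathcal B^*,\Z_2),
\]
whose Bockstein is $[\M_c^{DT_4}]^{vir}$.
\end{theorem}

We call the mod $2$ class the \emph{secondary virtual class}. The restriction to bundles is unnecessary.

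\begin{theorem}\label{B}(Theorem \ref{sheaves})
Assume $\Mb_c=\M_c$. There are canonical deformation invariant classes
\[
[\M_c]^{rot}\in H_{r+1}(\M_c\times S^1,\oo\boxtimes\Z_-^{\otimes r}),\qquad
[\M_c]^{sec}\in H_{r+1}(\M_c,\Z_2).
\]
If $\M_c$ is smooth and its self-dual obstruction bundle $Ob_+$ has rank $k$, then
\[
[\M_c]^{sec}=w_{k-1}(Ob_+)\cap[\M_c].
\]
\end{theorem}

In particular, sheaves of virtual dimension $-1$ have a deformation invariant count modulo $2$.

${}$\\
\textbf{Reduced classes and semi-stable sheaves}. There is a reduced secondary class of degree $r+\rho_c+1$ (Theorem \ref{reduced}). If it is non-zero, then $c$ stays algebraic in every polarized family in which it stays of Hodge type (Corollary \ref{vhc}). This gives a counterpart, for odd $r+\rho_c$, of the criterion of \cite{BKP} for the variational Hodge conjecture. For odd $r$ the assumption $\Mb_c=\M_c$ can also be dropped, at the cost of an auxiliary discrete choice (Theorem \ref{semistable}).

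${}$\\
\textbf{Computational examples}. The degree $r+1$ is non-negative exactly when $r\geq-1$. The new invariants are non-trivial for all odd $r$ in this range.

\begin{theorem}\label{C}(Theorem \ref{example})
There is a Calabi-Yau 4-fold $X$ with holonomy $SU(4)$, and for each $n\geq0$ a Chern character $c$ with $r=2n-1$, such that:
\begin{enumerate}
\item $\Mb_c=\M_c\cong\Hilb^n(\PP^2)$;
\item $\rho_c=0$, and the Cao-Leung, Borisov-Joyce, Oh-Thomas and Bae-Kool-Park classes of $\M_c$ are zero;
\item $\langle\mu^n,[\M_c]^{sec}\rangle=1\in\Z_2$, where $\mu$ is the first Chern class of a determinant line bundle.
\end{enumerate}
\end{theorem}

Since $\rho_c=0$, these invariants do not come from a Hodge theoretic reduction. We also show that, for the obstruction theories to which our construction applies, the coefficients $\Z_2$ cannot be improved and there is no similar count in virtual dimension below $-1$ (Proposition \ref{sharp}).

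${}$\\
\textbf{Comparisons with earlier work}. Discarding a negative definite half of the obstruction space is the idea of \cite{DT,CL,BJ}. Cao and Leung varied the phase of $\Omega$ to show that their class does not depend on it. Isotropic cones and their real parts are used by Oh and Thomas \cite{OT1,OT2}, and isolated zeros of isotropic sections in even rank are studied in \cite{KORT}. The cosections in Section 4 come from \cite{KP,BKP}, and the use of pairs from \cite{Mo,JS}. Our 4-fold belongs to the class of quotients studied in \cite{CGM}. What is new is the class over the whole circle, its deformation invariance and its non-vanishing.

Two points are not settled here. We compare the classes of Theorems \ref{A} and \ref{B} only for smooth moduli spaces. We also do not know whether the class in Theorem \ref{semistable} depends on its auxiliary choice when strictly semi-stable sheaves exist.

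${}$\\
\textbf{Content of the paper}: Section 2 contains two topological lemmas. Section 3 constructs the classes and proves their deformation invariance. Section 4 treats reduced classes and semi-stable sheaves. Section 5 proves Theorem \ref{C} and the optimality statement.

\section{The circle of phases}

\subsection{Homology classes over the circle}
Let $\oo$ be a local system with fiber $\Z$ on a space $B$, and let $\alpha\in H_{r+1}(B\times S^1,\oo\boxtimes\Z_-^{\otimes r})$. We define
\[
\alpha^{vir}\in H_r(B,\oo),\qquad\alpha^{sec}\in H_{r+1}(B,\Z_2).
\]
The first is the intersection of $\alpha$ with $B\times\{1\}$. The second is the push-forward to $B$ of the mod $2$ reduction of $\alpha$. When $\alpha=[M]^{rot}$, we write them as $[M]^{vir}$ and $[M]^{sec}$.

\begin{lemma}\label{bock}
For odd $r$, the map $\alpha\mapsto\alpha^{sec}$ is an isomorphism. Moreover $\alpha^{vir}=\beta(\alpha^{sec})$, where $\beta$ is the Bockstein of $0\to\oo\xrightarrow{2}\oo\to\Z_2\to0$.
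\end{lemma}
\begin{proof}
The cellular complex of $S^1$ with coefficients in $\Z_-$ is $\Z e_1\xrightarrow{2}\Z e_0$, which is a free resolution of $\Z_2$. Tensoring it with $C_*(B,\oo)$ gives the isomorphism. Represent $\alpha$ by a cycle $x\otimes e_0+y\otimes e_1$, so that $\partial x=\pm2y$. Then $\alpha^{sec}=[x]$ and $\alpha^{vir}=\pm[y]$. The signs do not matter because $2[y]=0$.
\end{proof}

A complex vector bundle $Ob$ with a non-degenerate quadratic form $q$ has a real form $Ob_+$ on which $q$ is positive definite. The corresponding real form for $zq$ is $z^{-1/2}Ob_+$. As $z$ varies, these form the bundle $Ob_+\boxtimes\lambda$. Suppose that the base is a compact complex manifold $M$ and that $Ob$ has rank $k$. Then
\[
w_k(Ob_+\boxtimes\lambda)=w_k(Ob_+)+w_{k-1}(Ob_+)\,w_1(\lambda).
\]
Hence the class $\alpha=e(Ob_+\boxtimes\lambda)\cap[M\times S^1]$ satisfies
\begin{equation}\label{smooth}
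\alpha^{vir}=e(Ob_+)\cap[M],\qquad\alpha^{sec}=w_{k-1}(Ob_+)\cap[M].
\end{equation}

\subsection{Projections with negative definite kernel}
On a singular moduli space the obstruction spaces jump in dimension, so we need a substitute for $Ob_+$.

Let $B$ be a compact metrizable space. Let $Z$ be a closed subset of a real vector bundle over $B$ whose fibers $Z_b$ are linear subspaces. Let $Q:Z\to\R$ be a continuous function which is a quadratic form on each fiber, possibly degenerate. We assume that
\[
\nu=\dim Z_b-(\text{negative index of }Q|_{Z_b})
\]
is independent of $b$. We put $Z^+=\{v\in Z\mid v\neq0,\ Q(v)\geq0\}$.

\begin{definition}
A \emph{self-dual projection} is a continuous fiberwise linear map $p:Z\to V$ to a real vector bundle of rank $\nu$, which has no zero on $Z^+$.
\end{definition}

\begin{lemma}\label{proj}
(1) Let $p:Z\to V$ and $p':Z\to V'$ be self-dual projections over an open subset of $B$. There is an isomorphism $g:V\to V'$ such that $(1-t)gp+tp'$ is a self-dual projection for all $t\in[0,1]$.

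(2) A self-dual projection exists over $B$.
\end{lemma}
\begin{proof}
(1) Fix a metric on $V'$. Call $g_b\in\Hom(V_b,V'_b)$ \emph{good} if $\langle g_bpv,p'v\rangle>0$ for all $v\in Z_b^+$. This condition is convex in $g_b$. It is open in the total space of $\Hom(V,V')$, since the unit vectors of $Z^+$ form a space which is proper over $B$.

We show that a good $g_b$ exists. The kernels $N$, $N'$ of $p$, $p'$ on $Z_b$ are negative definite of codimension at most $\nu$. So they are maximal negative definite subspaces. Put $P=N^\perp$. Then $Z_b=P\oplus N$, $\dim P=\nu$ and $Q\geq0$ on $P$. Both projections are isomorphisms on $P$, and we use them to identify $V_b$ and $V'_b$ with $P$.

The space $N'$ is the graph of a map $K:N\to P$ with $Q(Ky)<-Q(y)$ for $y\ne0$. For $x\in P$ and $y\in N$ we have
\[
p(x+y)=x,\qquad p'(x+y)=x-Ky.
\]
Add a small positive definite form to $Q|_P$. This gives an inner product $(\ ,\ )$ on $P$ with $Q(x)\leq|x|^2$, and with $|Ky|^2<-Q(y)$ for $y\neq0$. If $x+y\in Z_b^+$, then $-Q(y)\leq Q(x)$, so $|Ky|<|x|$ and $(x,x-Ky)>0$. Thus the map defined by $\langle g_b\,\cdot,\cdot\rangle=(\cdot,\cdot)$ is good.

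Every good map is injective, because $P\setminus0\subseteq Z_b^+$ and $p(P)=V_b$. A partition of unity now gives an isomorphism $g$ which is good at every point. For $v\in Z^+$, the vector $(1-t)gpv+tp'v$ has positive inner product with $p'v$, so it is not zero.

(2) At a point $b$, project along a maximal negative definite subspace. Extend this linear map to the ambient bundle near $b$. By the properness used above, the extension is a self-dual projection near $b$. Projections $p$, $p'$ on two open sets can be glued: identify $V$ with $V'$ on the overlap by (1), and combine $p$ and $p'$ with a partition of unity. We conclude by induction over a finite cover.
\end{proof}

By (1), the map $g$ acts on orientations as $p'\circ(p|_P)^{-1}$ does, for any $\nu$-dimensional subspace $P\subseteq Z_b$ on which $Q\geq0$. So the orientation local system of $V$ is canonically attached to $(Z,Q)$.

\section{Virtual cycle constructions}

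\subsection{The construction for $DT_4$ moduli spaces}
Fix a Hermitian bundle $E$ with $ch(E)=c$. The operator $*_4$ of \cite{DT,CL} on $\Omega^{0,2}(X,\mathrm{End}E)$ is anti-linear, and it becomes $\bar z*_4$ when $\Omega$ is replaced by $z\Omega$. The self-dual subspace then becomes $z^{-1/2}\Omega_+^{0,2}$. The projection to it is
\begin{equation}\label{piz}
\pi_z=u^{-1}\circ\pi_1\circ u,\qquad u^2=z.
\end{equation}
On $\mathcal B^*\times S^1$ we consider the section
\[
\mathbf s(A,z)=\big(i\Lambda F_A-\mathrm{const}\cdot\mathrm{id},\ \pi_zF_A^{0,2}\big).
\]
Its first entry lies in the Hermitian endomorphisms whose trace has integral zero. After gauge fixing, its linearization in $A$ is the elliptic operator
\[
D_{A,z}=\bar\partial_A^*\oplus\pi_z\bar\partial_A:\ \Omega^{0,1}(\mathrm{End}E)\to\big(\Omega^0(\mathrm{End}E)/\C\big)\oplus z^{-1/2}\Omega^{0,2}_+(\mathrm{End}E),
\]
of real index $r$ \cite[Section 5.1]{CL}. Let $\oo$ be the orientation system of $\det D_{A,1}$ on $\mathcal B^*$.

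\begin{theorem}\label{gauge}
Assume $\Mb_c=\M_c^{bdl}\neq\emptyset$. The section $\mathbf s$ defines a class
\[
[\M_c^{DT_4}]^{rot}\in H_{r+1}(\mathcal B^*\times S^1,\oo\boxtimes\Z_-^{\otimes r}).
\]
It is constant in any continuous family $X_t$, $t\in[0,1]$, along which the assumption holds. If $\oo$ is trivialized, then $[\M_c^{DT_4}]^{vir}$ is the class of \cite{CL}. For odd $r$ we have $[\M_c^{DT_4}]^{vir}=\beta[\M_c^{DT_4}]^{sec}$. If $\M_c$ is smooth, these classes are the images of those in (\ref{smooth}).
\end{theorem}
\begin{proof}
We use the argument of Lewis \cite{Le} at each phase. As $ch_2(E)$ has type $(2,2)$, Chern-Weil theory gives $\int\tr(F_A^{0,2}\wedge F_A^{0,2})\wedge z\Omega=0$. This quadratic form is negative definite on $\ker\pi_z$. So $\pi_zF_A^{0,2}=0$ implies $F_A^{0,2}=0$, and
\[
\mathbf s^{-1}(0)=\M_c^{DT_4}\times S^1.
\]
This space is compact by \cite{CL}.

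By (\ref{piz}), $D_{A,z}=u^{-1}D_{A,1}u$. When $z$ makes one turn, $u$ moves from $1$ to $-1$. The monodromy of the determinant line is therefore the action of $-1$ on kernel and cokernel, which is $(-1)^r$. So $\mathbf s$ is a Fredholm section of index $r+1$ with orientation system $\oo\boxtimes\Z_-^{\otimes r}$.

We take its localized Euler class \cite{Br}. Explicitly, a small generic finite rank perturbation near $\mathbf s^{-1}(0)$ cuts out a closed $(r+1)$-manifold transverse to $z=1$. Its twisted fundamental class is $[\M_c^{DT_4}]^{rot}$, and two perturbations are joined by a cobordism. The slice $z=1$ is a perturbed zero set of (\ref{dt4}), so it represents the class of \cite{CL}. For a family $X_t$, the total zero set is the product of $S^1$ with the compact total zero set used in \cite{CL}. Perturbing it gives a cobordism between the two ends.

The Bockstein formula is Lemma \ref{bock}. If $\M_c$ is smooth, then $\mathbf s$ vanishes cleanly with cokernel bundle $Ob_+\boxtimes\lambda$, which gives (\ref{smooth}).
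\end{proof}

\begin{remark}
Let $X$ be irreducible hyper-K\"ahler and $c=ch(\OO_X)$. Then $\Mb_c=\M_c^{bdl}$ is one reduced point with $\Ext^2=\C$, so $r=-1$. The class of \cite{CL} is zero, and the secondary class is the class of a point.
\end{remark}

\subsection{The construction for isotropic obstruction theories}
Let $M$ be a projective scheme. Let $\TT^\vee\to\mathbb L_M$ be an obstruction theory in the sense of \cite{BF}, i.e. a map which is bijective on $h^0$ and surjective on $h^{-1}$. We assume that $\TT$ has a finite locally free resolution
\[
W^0\xrightarrow{d}W^1\xrightarrow{d}W^2\to\cdots,\qquad a=\rk W^0.
\]
Let $Z\subseteq W^1$ be the kernel of $d$, as a closed subscheme of the total space. The stack $\mathfrak Z=[Z/W^0]$ depends only on $\TT$. For $x\in M$ we put $T_x=H^0(\TT|_x)$ and $Ob_x=H^1(\TT|_x)=Z_x/dW_x^0$. By \cite[Theorem 4.5]{BF}, the intrinsic normal cone of $M$ is a closed substack of $\mathfrak Z$. Its preimage is a cone $C\subseteq Z$ of pure dimension $a$.

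\begin{definition}\label{iso}
An \emph{isotropic obstruction theory} of virtual dimension $r$ is an obstruction theory as above with a regular function $q$ on $\mathfrak Z$, such that
\begin{enumerate}
\item[(i)] $q$ is a non-degenerate quadratic form on each $Ob_x$;
\item[(ii)] $2\dim T_x-\dim Ob_x=r$ for all $x$;
\item[(iii)] $q$ vanishes at every closed point of $C$.
\end{enumerate}
For a projective morphism $\mathcal N\to S$ to a smooth curve, we make the same definition with $\mathbb L_{\mathcal N/S}$ and the relative intrinsic normal cone.
\end{definition}

We apply Section 2.2 to $Z\times S^1$ over $M\times S^1$, with
\[
Q(v,z)=\mathrm{Re}\,\big(z\,q(v)\big).
\]
The negative index of $Q$ is $\dim Ob_x$, and $\dim_\R Z_x=2(a-\dim T_x+\dim Ob_x)$. So $\nu=2a-r$ is constant. Choose a self-dual projection $p:Z\times S^1\to V$.

Suppose that $Q\geq0$ on a $\nu$-dimensional subspace $P\subseteq Z_x$ at $z=1$. Then $Q\geq0$ on $e^{-i\theta/2}P$ at $z=e^{i\theta}$. Hence the monodromy of orientations around $S^1$ is $(-1)^\nu=(-1)^r$. The orientation system of $V$ is thus $\oo\boxtimes\Z_-^{\otimes r}$, where $\oo$ is its restriction to $z=1$.

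Regard $p$ as a section of the pull-back of $V$ to $C\times S^1$. By (iii), it vanishes exactly on the zero section $M\times S^1$. Pulling back the Thom class gives a class $e(V,p)$ of degree $\nu$, supported on $M\times S^1$.

\begin{definition}
Using the fundamental class of $C$ in Borel-Moore homology, we set
\[
[M]^{rot}=e(V,p)\cap[C\times S^1]\in H_{r+1}(M\times S^1,\oo\boxtimes\Z_-^{\otimes r}).
\]
\end{definition}

\begin{proposition}\label{indep}
The class $[M]^{rot}$ is independent of the projection and the resolution. If $M$ is smooth, it equals $e(Ob_+\boxtimes\lambda)\cap[M\times S^1]$.
\end{proposition}
\begin{proof}
By Lemma \ref{proj}(1), two projections are homotopic through sections which vanish only on $M\times S^1$. So they give the same class.

Let $W'^\bullet$ be a second resolution, and put $Z''=Z\times_{\mathfrak Z}Z'$. This is an abelian cone over the projective scheme $M$, so it embeds in a vector bundle. The cones $C$ and $C'$ have the same preimage $C''\subseteq Z''$. The sequence
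\[
0\to W'^0\to Z''\to Z\to0
\]
splits locally. Hence it has a continuous linear retraction $\kappa:Z''\to W'^0$, which identifies $C''$ with $C\times_MW'^0$. The map $(p,\kappa):Z''\times S^1\to V\oplus W'^0$ is a self-dual projection. By the Thom isomorphism, it defines the same class as $p$. The same holds with the resolutions exchanged, and the two projections on $Z''\times S^1$ give equal classes by the first paragraph.

If $M$ is smooth, then $\dim T_x$ and $\dim Ob_x$ are locally constant. So $Z$ is a vector bundle, $C$ is the subbundle $dW^0$, and $Z/C=Ob$. Choose a continuous splitting $Z\cong C\oplus Ob$ and project to $V=C\oplus(Ob_+\boxtimes\lambda)$. The formula follows from the Thom isomorphism for $C$.
\end{proof}

\begin{remark}
In the self-dual resolutions of \cite{OT1}, $W^1$ is an orthogonal bundle. At $z=1$ we can then take $p$ to be the real part $W^1\to W^1_+$. So $\oo$ is the usual system of $DT_4$ orientations, and $[M]^{vir}$ is the localized Euler class of $W^1_+$ on the Oh-Thomas cone.
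\end{remark}

\begin{proposition}\label{definv}
Let $\mathcal N\to S$ have an isotropic obstruction theory. Then so do its fibers $M_s$, and the classes $[M_s]^{rot}$ and $[M_s]^{sec}$ are deformation invariant.
\end{proposition}
\begin{proof}
The statement is local on $S$. Let $\mathcal C$ be the relative cone, of dimension $a+1$. The obstruction theory restricts to one on $M_s$, with cone $C_s\subseteq\mathcal C|_s$ \cite[Section 7]{BF}. So $C_s$ is isotropic. We also have
\begin{equation}\label{gysin}
i_s^![\mathcal C]=[C_s]\quad\text{in }H^{BM}_{2a}(\mathcal C|_s).
\end{equation}
We recall the proof of this standard fact. Embed $\mathcal N$ in $\PP^k\times S$. The fiber product of $\mathcal C$ and the normal cone of this embedding, over the intrinsic normal cone, is an affine bundle over both. So it is enough to treat the normal cone. The deformation to the normal cone carries two principal divisors, namely the cone itself and the fiber over $s$. The second is the deformation space of $M_s\subseteq\PP^k$ plus components contained in the first. The first divisor intersects those extra components in zero, as it is principal. So (\ref{gysin}) follows from the commutativity of intersections with divisors \cite[Theorem 2.4]{Fu}.

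Let $\Delta\subset S$ be a small disc. Choose a self-dual projection over its closure, and put
\[
\alpha=e(V,p)\cap[\mathcal C|_\Delta\times S^1]\in H^{BM}_{r+3}(\mathcal N|_\Delta\times S^1,\oo\boxtimes\Z_-^{\otimes r}).
\]
The map $i_s^!$ is the cap product with the orientation class $\theta_s\in H^2(\Delta,\Delta\setminus s)$ \cite[Section 19.2]{Fu}. So (\ref{gysin}) gives $[M_s]^{rot}=\theta_s\cap\alpha$. The image of $\theta_s$ in $H^2_c(\Delta)$ is independent of $s$, and $\mathcal N\to S$ is proper. Hence the image of $[M_s]^{rot}$ in the homology of $\mathcal N|_\Delta\times S^1$ is independent of $s$. Pushing forward gives the statement for $[M_s]^{sec}$.
\end{proof}

\subsection{The construction for Gieseker moduli spaces}
Condition (iii) for sheaves follows from the Darboux theorems of \cite{BBJ,Pa}. We need it only at closed points, where it has a short direct proof.

\begin{lemma}\label{arc}
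Let $(X_t,\Omega_t)$ be a polarized holomorphic family of Calabi-Yau 4-folds over a disc. Let $\F$ be a coherent sheaf on $X_0$ with $\int ch_2(\F)\wedge\Omega_t=0$ for all $t$. Given a flat extension of $\F$ over $\C[t]/t^k$, let $o_\F\in\Ext^2(\F,\F)$ be the obstruction to extending it over $\C[t]/t^{k+1}$. Then $q(o_\F)=0$.
\end{lemma}
\begin{proof}
First let $\F$ be locally free. Trivialize the family smoothly, so that $\Omega_t$ and $T_t^{0,1}\subset TX_0\otimes\C$ depend holomorphically on $t$. The given extension is described by complex connections $\nabla_t$, polynomial in $t$. Their curvature $R_t$ restricts to $\wedge^2T_t^{0,1}$ as $t^ko+O(t^{k+1})$, where $o$ is a Dolbeault representative of $\pm o_\F$. The product of a four-form with $\Omega_t$ depends only on its restriction to $T_t^{0,1}$. So Chern-Weil theory gives
\[
0=\int\tr(R_t\wedge R_t)\wedge\Omega_t=t^{2k}q(o_\F)+O(t^{2k+1}).
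\]

In general, take $N\gg0$ and an exact sequence
\[
0\to\mathcal K\xrightarrow{i}\mathcal G\to\F\to0,\qquad\mathcal G=\OO(-N)^{\oplus m},
\]
which extends over $\C[t]/t^k$. Let $\delta\in\Ext^1(\F,\mathcal K)$ be its class. Obstruction classes are natural, being products of Atiyah and Kodaira-Spencer classes \cite{HT}. As $o_{\mathcal G}=0$, we get $i\,o_{\mathcal K}=0$ and $o_{\mathcal K}\delta=\pm\delta o_\F$.

Since $\Ext^2(\mathcal G,\F)=0$, we can write $o_\F=\psi\delta$ with $\psi\in\Ext^1(\mathcal K,\F)$. Then $(o_{\mathcal K}\mp\delta\psi)\delta=0$, so $o_{\mathcal K}=\pm\delta\psi+\eta i$ for some $\eta\in\Ext^2(\mathcal G,\mathcal K)$. By the cyclic symmetry of the trace,
\[
\tr(o_{\mathcal K}^2)=\pm\tr(\delta\psi o_{\mathcal K})=\pm\tr(\psi o_{\mathcal K}\delta)=\pm\tr(o_\F^2).
\]
We may therefore replace $\F$ by $\mathcal K$. After four such steps the sheaf is locally free.
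\end{proof}

Let $\mathfrak F$ be the universal sheaf, possibly twisted, and let $\pi$ be the projection along $X$. The derived structure of $\M_c$ gives an obstruction theory \cite{STV} with
\[
\TT=\mathrm{Cone}\big(\OO\to R\mathcal Hom_\pi(\mathfrak F,\mathfrak F)\big)[1].
\]
Its obstruction classes are the usual ones of sheaves. The same holds over a base $S$.

\begin{theorem}\label{sheaves}
Assume $\Mb_c=\M_c$. Then $\TT$ and the Serre duality form are an isotropic obstruction theory of virtual dimension $r$. The classes $[\M_c]^{rot}$ and $[\M_c]^{sec}$ are deformation invariant in every family $(X_s,c)$ without strictly semi-stable sheaves. The class $[\M_c]^{sec}$ depends only on $(X,\OO_X(1),c)$. If $\M_c$ is smooth, it is given by (\ref{smooth}).
\end{theorem}
\begin{proof}
We check Definition \ref{iso} for the relative moduli space $\mathcal N\to S$ of a family. This includes constant families. The Yoneda square and the trace are defined over any base, so $q$ is a regular function on $\mathfrak Z$. We have $T_\F=\Ext^1(\F,\F)$ and $Ob_\F=\Ext^2(\F,\F)$. So (i) and (ii) follow from Serre duality.

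A non-zero closed point of a normal cone is the leading term of the defining equations along an arc in the ambient space. Thus a closed point of the cone maps to the obstruction class of some $\mathrm{Spec}\,\C[t]/t^k\to\mathcal N$, relative to an extension $\mathrm{Spec}\,\C[t]/t^{k+1}\to S$; see \cite[Proposition 4.7]{BF}. Extend the latter map to a holomorphic disc. As $ch_2$ has type $(2,2)$ along the disc, Lemma \ref{arc} gives (iii).

Now apply Propositions \ref{indep} and \ref{definv}. Rescaling $\Omega$ only rotates $S^1$, so it does not change $[\M_c]^{sec}$.
\end{proof}

We obtain invariants in $\Z_2$ by pairing $[\M_c]^{sec}$ with classes which extend over families. For moduli spaces of ideal sheaves, with universal ideal $\mathfrak I$, we will use
\[
\mu(u)=c_1\big(\pi_!(\mathfrak I\otimes u)\big)\in H^2(\M_c,\Z),\qquad u\in K^0_{top}(X).
\]

\section{Reduced classes and semi-stable sheaves}

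\subsection{The reduced secondary class}
For $\xi\in H^1(X,T_X)$, put $ob(\xi)=\xi\lrcorner At(\F)\in\Ext^2(\F,\F)$. Pairing with $ob(\xi)$ under $q$ defines a linear function $\sigma_\xi$ on $\mathfrak Z$. We use two known facts.

(a) The functions $\sigma_\xi$ are the components of the semi-regularity map $\Ext^2(\F,\F)\to H^3(X,\Omega^1_X)$. Up to a non-zero constant, $\sigma_\xi(ob(\xi'))=\mathsf B_c(\xi,\xi')$ \cite[Section 1.4]{BKP}.

(b) In the situation of Lemma \ref{arc}, if $ch_2(\F)$ stays of type $(2,2)$, then this semi-regularity map kills $o_\F$ \cite[Section 5]{BuF}.

\begin{theorem}\label{reduced}
Assume $\Mb_c=\M_c$. Let $\Xi\subseteq H^1(X,T_X)$ be a subspace of dimension $\rho\leq\rho_c$ on which $\mathsf B_c$ is non-degenerate. There is a class
\[
[\M_c]^{sec}_\Xi\in H_{r+\rho+1}(\M_c,\Z_2),
\]
equal to $[\M_c]^{sec}$ for $\Xi=0$. It is deformation invariant in families without strictly semi-stable sheaves in which $\Xi$ extends to a non-degenerate subbundle.
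\end{theorem}
\begin{proof}
Let $Z^{red}\subseteq Z$ be the common kernel of the $\sigma_\xi$, $\xi\in\Xi$. By (a), $ob(\Xi)$ is a non-degenerate subspace of dimension $\rho$ in every $Ob_x$, and $Z_x^{red}/dW_x^0$ is its orthogonal complement. So $Z^{red}\times S^1$ has constant $\nu=2a-r-\rho$. By (b) and the proof of Theorem \ref{sheaves}, the closed points of the cone lie in $Z^{red}$, also in families. The construction and the proofs of Section 3.2 therefore apply with $Z^{red}$ in place of $Z$.
\end{proof}

\begin{corollary}\label{vhc}
Assume $\Mb_c=\M_c$ and $[\M_c]^{sec}_\Xi\neq0$ for some $\Xi$. Let $(X_s,c)$ be a family over a connected curve, with $X_0=X$ as polarized varieties. Then every $X_s$ carries a semi-stable sheaf with Chern character $c$.
\end{corollary}
\begin{proof}
The relative moduli space $\mathcal N$ of semi-stable sheaves is projective over $S$. If it does not surject onto $S$, its image is finite. Shrink $S$ around $0$, so that $\mathcal N$ is supported over $0$ and $\Xi$ extends to a non-degenerate subbundle. Then $\mathcal N=\M_c$ as topological spaces, and all other fibers are empty. Theorem \ref{reduced} gives $[\M_c]^{sec}_\Xi=0$, a contradiction.
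\end{proof}

\subsection{Strictly semi-stable sheaves}
Let $r$ be odd and $\Mb_c\neq\emptyset$. Choose $u\in K^0_{top}(X)$ with $\chi(\F\otimes u)$ odd for $\F\in\Mb_c$. The dual of any sheaf of class $c$ will do. Fix $N\gg0$ and put $m=\chi(\F(N))$.

Let $\mathcal P$ be the moduli space of pairs $(\F,\varphi)$, where $\F$ is semi-stable of class $c$, and $\varphi:\OO_X(-N)\to\F$ is a non-zero map which factors through no proper subsheaf with the same reduced Hilbert polynomial. It is a fine projective moduli space, also in families; see \cite{LP} and \cite[Section 12.1]{JS}. Let $\Pi:\mathcal P\to\Mb_c$ be the forgetful map, and put $h=c_1(\pi_!(\mathfrak F\otimes u))\in H^2(\mathcal P,\Z)$.

\begin{theorem}\label{semistable}
The scheme $\mathcal P$ has an isotropic obstruction theory of virtual dimension $r+2m-2$. For fixed $(N,u)$, the class
\[
[\Mb_c]^{sec}_{N,u}=\Pi_*\big(h^{m-1}\cap[\mathcal P]^{sec}\big)\in H_{r+1}(\Mb_c,\Z_2)
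\]
is deformation invariant over simply connected open subsets of the base of any family for which $N$ is large enough. It equals $[\M_c]^{sec}$ if $\Mb_c=\M_c$.
\end{theorem}
\begin{proof}
The scheme $\mathcal P$ is open in the total space of the vector bundle $\pi_*\mathfrak F(N)$ over the stack of semi-stable sheaves. The derived structure of this stack gives an obstruction theory on $\mathcal P$ \cite{STV}, with an exact triangle
\[
\pi_*\mathfrak F(N)\to\TT_{\mathcal P}\to R\mathcal Hom_\pi(\mathfrak F,\mathfrak F)[1].
\]
So $Ob=\Ext^2(\F,\F)$, and the obstruction class of a pair is that of its sheaf. The tangent space has dimension $m+ext^1(\F,\F)-hom(\F,\F)$. Hence (i) and (ii) hold, with virtual dimension $2m-\chi(\F,\F)$. Lemma \ref{arc} does not require stability, so (iii) holds as before. Over a simply connected base, $u$ and $h$ extend over the family. Proposition \ref{definv} then gives the deformation invariance.

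If $\Mb_c=\M_c$, then $\Pi$ is a smooth fibration with fiber $\PP^{m-1}$. The obstruction theories are compatible, with triangle $T_\Pi\to\TT_{\mathcal P}\to\Pi^*\TT$. A resolution $W^\bullet$ of $\TT_{\mathcal P}$ gives the resolution $W^0/T_\Pi\to W^1\to\cdots$ of $\Pi^*\TT$. These have the same $Z$, and the cone of $\mathcal P$ is the pull-back of the intrinsic normal cone of $\M_c$. The change of resolution in Proposition \ref{indep} now shows that $[\mathcal P]^{sec}$ is the smooth pull-back of $[\M_c]^{sec}$. The degree of $h^{m-1}$ on a fiber is $\chi(\F\otimes u)^{m-1}$, which is odd. The last claim follows.
\end{proof}

\section{Computational examples}

\subsection{A Calabi-Yau 4-fold containing a plane}
Let $A_1$, $A_2$ be elliptic curves and $A=A_1\times A_2$. Let $Y\subset\Hilb^3(A)$ be the generalized Kummer 4-fold of subschemes with sum zero. It is irreducible hyper-K\"ahler \cite{Be}, with symplectic form $\sigma$. The projections of $A$ induce maps
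\[
g_i:Y\to|\OO_{A_i}(3\cdot0)|\cong\PP^2,\qquad i=1,2.
\]
For a $3$-torsion point $\tau\in A_2$, let $P_\tau\subset Y$ be the locus of subschemes of the curve $A_1\times\{\tau\}$. These are nine disjoint sections of $g_1$. They are planes, hence Lagrangian, so their normal bundle is $\Omega^1_{\PP^2}$ and $P_\tau^2=3$.

The planes are translates of each other in $\Hilb^3(A)$, and $H^2(\Hilb^3(A),\C)\to H^2(Y,\C)$ is onto \cite[Proposition 8]{Be}. Therefore
\begin{equation}\label{lines}
\text{the lines in all the planes }P_\tau\text{ have the same class in }H_2(Y,\mathbb Q).
\end{equation}

The map $(x,y)\mapsto(x,-y)$ induces an involution $\iota$ of $Y$ with $\iota^*\sigma=-\sigma$ and $\iota(P_\tau)=P_{-\tau}$. Its fixed locus $Y^\iota$ is a disjoint union of smooth Lagrangian surfaces. One of them is $P_0$, and the other eight planes do not meet $Y^\iota$. Let $b:\widetilde Y\to Y$ be the blow-up of $Y^\iota$, and let
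\[
f:\widetilde Y\to X=\widetilde Y/\iota
\]
be the quotient, as in \cite{CGM}. Then $X$ is the crepant resolution of the transversal $A_1$ singularities of $Y/\iota$, and $\sigma^2$ descends to a volume form $\Omega$. Since $\widetilde Y$ is simply connected and $\iota$ has fixed points, $X$ is simply connected. Also $H^i(\OO_X)=H^i(\OO_Y)^\iota=0$ for $i=1,2,3$. By the decomposition theorem \cite{Be}, $X$ has holonomy $SU(4)$.

The exceptional divisor $D$ of $X\to Y/\iota$ is a $\PP^1$-bundle over $Y^\iota$, and $D\cdot\ell=-2$ for each fiber $\ell$. Let $\varpi:D_0\to P_0\cong\PP^2$ be its component over $P_0$. The map $g_1$ is $\iota$-invariant, so it induces $g:X\to\PP^2$ with $g|_{D_0}=\varpi$.

Fix $\tau\neq0$, and let $P\subset X$ be the common image of $P_\tau$ and $P_{-\tau}$. It is a plane disjoint from $D$, with normal bundle $\Omega^1_P$.

\begin{lemma}\label{rho}
We have $\xi\lrcorner[P]=0$ for every $\xi\in H^1(X,T_X)$.
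\end{lemma}
\begin{proof}
It is enough to show that the image of $\xi$ in $H^1(P,N_{P/X})$ is zero. Indeed, $P$ then extends to the first order deformation given by $\xi$, so its class stays of Hodge type to first order \cite{Bl}.

By the blow-up formula, $f^*(\xi\lrcorner\Omega)\in H^1(\widetilde Y,\Omega^3_{\widetilde Y})$ is the sum of $b^*\eta$ and a Gysin image from the exceptional divisor, where $\eta\in H^{3,1}(Y)$ is $\iota$-invariant. The Gysin image restricts to zero near $P_\tau$. Since $\sigma\wedge:\Omega^1_Y\to\Omega_Y^3$ is an isomorphism, we have $\eta=\sigma\wedge\gamma$ with $\gamma\in H^{1,1}(Y)$ and $\iota^*\gamma=-\gamma$.

Under $N_{P/X}\cong\Omega^1_{P_\tau}$, the image of $\xi$ is a constant multiple of $\gamma|_{P_\tau}$. The degrees of $\gamma$ on the lines of $P_\tau$ and $P_{-\tau}$ are opposite by anti-invariance, and equal by (\ref{lines}). So $\gamma|_{P_\tau}=0$.
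\end{proof}

\subsection{The moduli spaces}
For $n\geq0$ and $\zeta\in\Hilb^n(\PP^2)$, put
\[
\Sigma_\zeta=P\sqcup\varpi^{-1}(\zeta)\subset X,\qquad c=ch(I_{\Sigma_\zeta}).
\]
By the Riemann-Roch theorem, $r=2\chi(\OO_{\Sigma_\zeta})-P^2=2n-1$. Torsion-free sheaves of rank one are stable for every polarization, so $\Mb_c=\M_c$. As $X$ is simply connected, every sheaf in $\M_c$ is the ideal sheaf of a subscheme of dimension two.

\begin{lemma}\label{points}
Every subscheme $\Sigma\subset X$ with $ch(I_\Sigma)=c$ equals $\Sigma_\zeta$ for a unique $\zeta\in\Hilb^n(\PP^2)$.
\end{lemma}
\begin{proof}
\emph{Step 1: the two-dimensional cycle $[\Sigma]$ is $P$.}
The cycle $\Gamma=b_*f^*[\Sigma]$ on $Y$ is effective and rationally homologous to $P_\tau+P_{-\tau}$. Let $h_i=g_i^*\OO(1)$, and let $H$ be ample on $Y$. Then
\[
\Gamma\cdot h_2\cdot H=0,\qquad\Gamma\cdot h_1^2=2.
\]
By the first equation, each component of $\Gamma$ lies in a fiber of $g_2$.

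Let $U\subset|\OO_{A_1}(3\cdot0)|$ be the open set of reduced divisors. A point of $g_1^{-1}(U)\cap g_2^{-1}(y_1+y_2+y_3)$ has the form $\{(x_1,y_1),(x_2,y_2),(x_3,y_3)\}$, where the $x_i$ are distinct and have sum zero. So this locus is an irreducible surface. Its degree over $U$ is $6$, $3$ or $1$, according as the $y_i$ take three values, two values or one value. In the last case its closure is the plane $P_{y_1}$.

The second equation now gives $\Gamma\geq P_{\tau'}+P_{\tau''}$ for some $\tau',\tau''$. By (\ref{lines}) both sides have the same $H$-degree, so they are equal. Intersecting with $P_\tau$ shows that $\tau\in\{\tau',\tau''\}$. Thus $[\Sigma]-P$ is effective and has degree zero, so it is zero.

\emph{Step 2: the curves in $\Sigma$.}
The sheaf $I_P/I_\Sigma$ has dimension at most one, and its Chern character is $n\cdot ch(\OO_\ell)$ for a fiber $\ell$ of $\varpi$. Its one-dimensional cycle has degree zero on the pull-back of an ample class of $Y/\iota$. So the cycle consists of fibers of $D\to Y^\iota$. Intersecting with the components of $D$ shows that these fibers lie in $D_0$ and have total multiplicity $n$.

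Hence $\Sigma=\Sigma_1\sqcup\Sigma_2$, where $\Sigma_2$ is supported on these fibers and $\Sigma_1$ contains $P$ with finite colength $k$. Comparing Euler characteristics gives $\chi(\OO_{\Sigma_2})=n-k$.

\emph{Step 3: the scheme structure.}
Filter $\OO_{\Sigma_2}$ by the powers $I_{D_0}^j$. Refine this filtration by the powers of the ideal in $D_0$ of the supporting fibers. Each graded piece is a sum of sheaves $G$ on single fibers $\ell$, and $G$ is a quotient of a sum of copies of $\OO_\ell(2j)$. Such a sheaf satisfies $\chi(G)\geq\rk G$. For $G\neq0$, equality holds only if $j=0$ and $G$ is a trivial bundle.

The ranks add up to $n$, so $n-k\geq n$. Therefore $k=0$ and equality holds for every piece. It follows that $\Sigma_2\subset D_0$ and that $\OO_{\Sigma_2}$ is an iterated extension of sheaves $\OO_\ell$. For such an extension, $\varpi^*\varpi_*\OO_{\Sigma_2}\to\OO_{\Sigma_2}$ is an isomorphism. By faithful flatness, $\OO_{\PP^2}\to\varpi_*\OO_{\Sigma_2}$ is onto. So $\Sigma_2=\varpi^{-1}(\zeta)$ for a unique $\zeta$ of length $n$.
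\end{proof}

For a line bundle $L$ on $\PP^2$, let $L^{[n]}$ be the tautological bundle on $\Hilb^n(\PP^2)$ with fiber $H^0(L|_\zeta)$.

\begin{lemma}\label{ob}
We have $\M_c\cong\Hilb^n(\PP^2)$ as schemes, and $Ob_+\cong\R\oplus(\OO(-3)^{[n]})^*$ as real vector bundles.
\end{lemma}
\begin{proof}
Write $\Sigma=\Sigma_\zeta$, $I=I_\Sigma$ and $G=\varpi^*\OO_\zeta$. We have $H^i(\OO_\Sigma)=0$ for $i>0$. With Serre duality and $H^1(\OO_X)=H^2(\OO_X)=0$, this gives $\Ext^1(I,\OO_X)=\Ext^2(I,\OO_X)=0$.

Let $\delta\in\Ext^1(\OO_\Sigma,I)$ be the class of $0\to I\to\OO_X\to\OO_\Sigma\to0$. Composition with $\delta$ gives a surjection $\Hom(I,\OO_\Sigma)\to\Ext^1(I,I)$ and isomorphisms
\begin{equation}\label{ext2}
\Ext^2(I,I)\xleftarrow{\ \sim\ }\Ext^1(I,\OO_\Sigma)\xrightarrow{\ \sim\ }\Ext^2(\OO_\Sigma,\OO_\Sigma).
\end{equation}
As $\tr((\delta\psi)^2)=\pm\tr((\psi\delta)^2)$, the quadratic forms at the two ends agree up to sign.

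We have $H^0(N_{P/X})=0$. We also have $H^0(G(D_0))=0$, because $D_0\cdot\ell=-2$. Therefore
\[
\Hom(I,\OO_\Sigma)=\Hom_{D_0}(\varpi^*I_\zeta,\varpi^*\OO_\zeta)=\Hom_{\PP^2}(I_\zeta,\OO_\zeta),
\]
which has dimension $2n$. By Lemma \ref{points}, the morphism $\Hilb^n(\PP^2)\to\M_c$ is bijective. So $\M_c$ is irreducible of dimension $2n$, with tangent spaces of dimension at most $2n$. Hence it is smooth, and the morphism is an isomorphism.

The bundle $Ob$ has rank $4n-r=2n+1$. By (\ref{ext2}), it is the orthogonal sum of the constant bundle with fiber $\Ext^2(\OO_P,\OO_P)$ and a bundle $Ob'$ with fiber $\Ext^2_X(G,G)$. The case $n=0$ shows that the first summand has rank one. So $Ob'$ has rank $2n$.

For the divisor $D_0\subset X$ there is an exact sequence
\[
0=\Hom_{D_0}(G,G(D_0))\to\Ext^2_{D_0}(G,G)\to\Ext^2_X(G,G),
\]
and $\Ext^i_{D_0}(G,G)=\Ext^i_{\PP^2}(\OO_\zeta,\OO_\zeta)$ for all $i$. For $i=4$ this group is zero, so the image of the last arrow is isotropic. For $i=2$ it is $H^0(\OO_\zeta(-3))^*$, of dimension $n$.

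All these maps are defined for the universal family. So $(\OO(-3)^{[n]})^*$ is a maximal isotropic subbundle of $Ob'$. Taking real parts maps it isomorphically onto $Ob'_+$.
\end{proof}

\subsection{The invariants}
Put $\mu=\mu(\OO_X-g^*\OO(1))$.

\begin{theorem}\label{example}
For every $n\geq0$, the class $c$ above has $r=2n-1$ and $\rho_c=0$. The virtual classes of \cite{CL,BJ,OT1,BKP} on $\M_c\cong\Hilb^n(\PP^2)$ are zero, while
\[
[\M_c]^{sec}=c_n(\OO(-3)^{[n]})\cap[\Hilb^n(\PP^2)]\bmod2,\qquad\langle\mu^n,[\M_c]^{sec}\rangle=1.
\]
\end{theorem}
\begin{proof}
As $ch_2=-[P]$, Lemma \ref{rho} gives $\rho_c=0$. So the four classes all have the odd real degree $r$. The two algebraic ones are then zero by definition. The other two vanish because $\Hilb^n(\PP^2)$ has a paving by affine spaces, and hence no odd homology. The formula for $[\M_c]^{sec}$ follows from (\ref{smooth}) and Lemma \ref{ob}.

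In $K$-theory, $I_{\Sigma_\zeta}=\OO_X-\OO_P-\varpi^*\OO_\zeta$, and the first two terms are constant along $\M_c$. Thus
\[
\mu=c_1(\OO(1)^{[n]})-c_1(\OO^{[n]}).
\]
This is the class of the divisor of subschemes which meet a fixed line.

A smooth plane curve of degree $d\geq1$ defines a section of $\OO(d)^{[n]}$. Its zero scheme is the $n$-th symmetric power of the curve, on which $\mu^n$ has degree $d^n$. So
\[
\int_{\Hilb^n(\PP^2)}c_n(\OO(d)^{[n]})\,\mu^n=d^n.
\]
The left side is a polynomial in $d$ by the Grothendieck-Riemann-Roch theorem. The identity therefore holds at $d=-3$, and $(-3)^n$ is odd.
\end{proof}

\begin{remark}
Here $Ob_+$ has a nowhere vanishing section. So at any one phase the moduli space can be perturbed to the empty set. The theorem shows that this cannot be done for all phases at once.
\end{remark}

\subsection{Optimality of the coefficients and of the range}
A smooth moduli space with obstruction bundle of rank one contributes its fundamental class modulo $2$. Local models show that no theory of the same generality can count it more finely. We do not claim that these models occur on compact Calabi-Yau 4-folds.

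\begin{proposition}\label{sharp}
Fix $k\geq0$, $j\geq1$, an abelian group $R$ and $\epsilon\in R$. Suppose that a class in $H_{2k}(M,R)$ is assigned to each projective scheme $M$ with an isotropic obstruction theory of virtual dimension $2k-j$. Suppose that it is deformation invariant, and equals $\epsilon[M]$ when $M$ is a disjoint union of copies of $\PP^k$ with trivial obstruction bundle. Then $2\epsilon=0$ if $j=1$, and $\epsilon=0$ if $j\geq2$.
\end{proposition}
\begin{proof}
Let $q$ be a non-degenerate form on $\C^{j+2}$, and let $s_t:\C\to\C^{j+2}$ be polynomial in $(x,t)$ with $q(s_t)=0$. The zero scheme of $s_t$ has the isotropic obstruction theory
\[
\OO\xrightarrow{ds_t}\OO^{j+2}\xrightarrow{ds_t^*}\OO,
\]
of virtual dimension $-j$, relative to the $t$-line. In the cases below, the zero scheme is finite over that line. We take its product with the unobstructed space $\PP^k$.

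For $j=1$, let $q=v_1^2+v_2v_3$ and consider
\[
s_t(x)=(0,\,x^2-t,\,0),\qquad s'_t(x)=(tx,\,x^2,\,-t^2).
\]
These agree at $t=0$. The map $s'_t$ has no zeros for $t\neq0$, so the class of the central fiber is zero. The map $s_t$ has two reduced zeros for $t\ne0$. Hence $2\epsilon[\PP^k]=0$ in the homology of its total space $\C\times\PP^k$.

For $j\geq2$, let $q=v_1v_2+v_3v_4+v_5^2+\cdots+v_{j+2}^2$ and $s_t(x)=(x,0,t,0,\ldots,0)$. There is one reduced zero at $t=0$ and none otherwise. So $\epsilon=0$.
\end{proof}

Signs coming from orientations do not help when $j$ is odd. In the family of forms $t^2q$, $t\in\C^*$, an orientation at $t=1$ continues to the opposite orientation at $t=-1$. This again forces $2\epsilon=0$.

\end{document}
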